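# Secant defects are logarithmic, and linear normality holds down to half the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^N$ be a smooth nondegenerate complex projective variety of dimension $n$ whose secant variety is not $\mathbb P^N$. Zak proved that its secant defect $\delta$ is at most $n/2$. We prove, using K-theory, that $2^{\lceil\delta/2\rceil}$ divides the rank of the Gauss map of the secant variety. It follows that $\delta\le 2\log_2 n+2$, and that every smooth subvariety of $\mathbb P^N$ of dimension at least $N/2+\log_2N$ is linearly normal. This replaces the constant $2/3$ of Hartshorne and Zak by the optimal constant $1/2$. For varieties with quadratic entry loci, other than quadrics, we prove the conjectured bound $\delta\le 8$.

## 1. Introduction

We work over $\mathbb C$, and varieties are irreducible. Let $X\subsetneq\mathbb P^N$ be smooth and nondegenerate, of dimension $n$ and codimension $c$. Let $S$ be its secant variety and
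$$\delta=2n+1-\dim S$$
its secant defect. The variety $X$ projects isomorphically into $\mathbb P^{N-1}$ exactly when $S\ne\mathbb P^N$. A variety is *linearly normal* if every section of $\mathcal O_X(1)$ is the restriction of a linear form.

### Previous results

Zak [Z] proved that $S\neq\mathbb P^N$ implies $\delta\le n/2$. Equivalently, smooth varieties with $n\ge 2c-1$ are linearly normal, as Hartshorne [H] had conjectured. Zak also showed that $\delta=n/2$ only for the four Severi varieties. These are the complexified projective planes over $\mathbb R,\mathbb C,\mathbb H,\mathbb O$, with $\delta=1,2,4,8$.

Lazarsfeld and Van de Ven [LV] asked how large $\delta$ can be when $S\ne\mathbb P^N$. No example with $\delta>8$ is known. To my knowledge, however, the coefficient $1/2$ in Zak's bound has not been improved for general smooth varieties.

Atiyah and Berndt [AB] asked for a topological explanation of Zak's theorem and suggested K-theory. Power-of-two restrictions have been obtained under extra hypotheses:

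- Landsberg [La, Theorem 6.26] constructed a Clifford module, assuming a condition on the second fundamental form.
- Call $X$ an *LQEL manifold* if two general points of $X$ lie on a $\delta$-dimensional quadric contained in $X$. For these, Russo [R, Theorem 2.8] proved that $2^{\lfloor(\delta-1)/2\rfloor}$ divides $n-\delta$. Fu [Fu] deduced a linear normality bound for this class.
- Nash [N] reproved Russo's theorem from the K-theory of quadrics. Severi varieties are LQEL by Zak's work, so this gave a K-theoretic proof of the restriction on their dimensions.

The LQEL condition is very restrictive: for $\delta>0$ it forces $X$ to be rational [IR1]. Even in this class no absolute bound on $\delta$ was known. A conjecture of Ionescu and Russo predicts $\delta\le8$ apart from quadrics; see [IR1, Remark 3.8] and [IR2, §4].

### New results

The *Gauss map* of $S$ sends a smooth point to its embedded tangent space. Its *rank* is the dimension of its image.

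**Theorem A.** *Let $X\subset \mathbb P^N$ be smooth and nondegenerate, with $S\ne\mathbb P^N$ and $\delta\ge1$. The rank of the Gauss map of $S$ is an even number $2m$, where*
$$\delta\le m\le n-\delta\qquad\text{and}\qquad 2^{\lfloor(\delta-1)/2\rfloor}\ \text{ divides }\ m .$$
*In particular $n\ge\delta+2^{\lfloor(\delta-1)/2\rfloor}$, and so $\delta\le 2\log_2(n-\delta)+2$.*

The new assertion is the divisibility, for an arbitrary smooth variety. The inequalities on $m$ are essentially known ([Z], [La, §7]), and we reprove them along the way.

Theorem A contains Zak's inequality $n\ge2\delta$. If $n=2\delta$, it gives $m=\delta$, and divisibility forces $\delta\in\{1,2,4,8\}$. For $\delta=1,\dots,8$, the least dimensions that the theorem allows are
$$n=2,\ 4,\ 7,\ 8,\ 13,\ 14,\ 15,\ 16 .$$
All are attained, by the Severi varieties and their linear sections. Beyond this range the bound grows exponentially. For example, $\delta=21$ requires $n\ge1045$, where Zak's theorem gives $n\ge42$.

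**Theorem B.** *A smooth projective variety of dimension $n$ and codimension $c\ge1$ in $\mathbb P^N$ is linearly normal if*
$$n\ \ge\ c+2\lceil\log_2c\rceil .$$
*In particular, this holds if $n\ge N/2+\log_2N$.*

Only the logarithmic term can be improved. Indeed, for $a\ge6$ the Grassmannian $\mathrm{Gr}(2,a)$ has $\delta=4$, and it projects isomorphically to a variety with $n=c+3$ that is not linearly normal. For $c=9$ the bound is exact, as the projected $16$-dimensional Severi variety shows.

**Theorem C.** *Let $X$ be an LQEL manifold that is not a quadric; we allow $S=\mathbb P^N$. Then $\delta\le8$. If $\delta=7$, then $n=15$. If $\delta=8$, then $X$ is the complexified Cayley plane $E_6/P_1\subset\mathbb P^{26}$ or an isomorphic projection of it.*

Section 6 gives two consequences. Whether $\delta\le 8$ for every smooth $X$ with $S\neq\mathbb P^N$ remains open.

### Method

Nash, following Fujita–Roberts [FR] and Tango [T], shows that $1+\mathcal O(1)$ divides a certain integer in the K-theory of a quadric. We use a relation of the same form. For general $X$, though, the entry loci are not quadrics, and neither their tangent bundles nor their K-theory are known.

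Two steps overcome this. First, the Gauss map of $S$ produces a vector bundle on a general entry locus that behaves like a spinor bundle (Section 3). Second, its K-class extends to the abstract secant variety, whose topology in low degrees is controlled by the Barth–Larsen theorem (Section 4).

## 2. The abstract secant variety

From now on $X\subsetneq \mathbb P^N=\mathbb P(V)$ is smooth and nondegenerate, with $\delta\ge1$. Projective bundles parametrize lines. Put
$$s=\dim S,\qquad k=\lfloor(\delta-1)/2\rfloor .$$

Let $Z$ be the blow-up of $X\times X$ along the diagonal. Write $E$ for the exceptional divisor, $p_1,p_2$ for the projections to $X$, and $\iota$ for the involution exchanging the factors. Each point of $Z$ determines a secant or tangent line, and these lines form a rank two subbundle $\ell\subset V\otimes\mathcal O_Z$.

Let $J=\mathbb P(\ell)$. This is a smooth projective variety of dimension $2n+1$ with a surjection
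$$f:J\to S .$$
We use $E,p_i,\iota$ also for the corresponding objects on $J$, so $f\circ\iota=f$. Put
$$L_i=p_i^*\mathcal O_X(1),\qquad M=f^*\mathcal O_S(1),\qquad \Sigma_u=f^{-1}(u).$$
Let $T_i\subset V\otimes\mathcal O_J$ be the pullback by $p_i$ of the bundle of affine tangent spaces of $X$. It has rank $n+1$.

**Coordinates near $E$.** Let $g$ be a holomorphic map from an open subset of $\mathbb C^n$ to $V\setminus 0$ that lifts a chart of $X$. After a linear change of the chart, $Z$ has coordinates $(a,v,t)$ near a given point of $E$, with $v=(1,v_2,\dots,v_n)$, such that
$$p_1=[g(a)],\qquad p_2=[g(a+tv)],\qquad E=\{t=0\}.$$
The bundle $\ell$ has a frame consisting of $g(a)$ and
$$d=\frac{g(a+tv)-g(a)}{t}=\partial_vg(a)+\tfrac t2\,\partial_v^2g(a)+O(t^2).$$
The map $f$ is the projectivization of
$$\Phi(\alpha,\beta,a,v,t)=\alpha\, g(a)+\beta\, d(a,v,t).\tag{1}$$

**Lemma 1.** *On $f^{-1}(S\setminus X)$ we have*
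$$L_1\cong L_2\cong M(E),\qquad \ell/M^{-1}\cong L_1^{-1},\qquad T_{J/Z}\cong\mathcal O(-E).$$
*For $u\in S\setminus X$, the bundles $L_1,L_2,\mathcal O(E)$ restrict to the same ample bundle on $\Sigma_u$.*

*Proof.* The map $L_2^{-1}\to\ell/L_1^{-1}$ is an isomorphism off $E$, and near $E$ it sends $g(a+tv)$ to $t\,d$. Hence $\ell/L_1^{-1}\cong L_2^{-1}(E)$.

Over $S\setminus X$ we have $\ell=M^{-1}\oplus L_1^{-1}$. This gives $\ell/M^{-1}\cong L_1^{-1}$ and $L_2\cong M(E)$. By symmetry $L_1\cong M(E)$. Therefore $T_{J/Z}=\mathcal Hom(M^{-1},\ell/M^{-1})\cong\mathcal O(-E)$.

The map $(p_1,p_2)$ is injective on $\Sigma_u$, because the line is determined by $u$ and $p_1$. So $L_1\otimes L_2$ is ample on $\Sigma_u$, while $M$ is trivial there. ∎

We use the classical fact that the closure of a general fibre of a Gauss map is a linear space [Z, Ch. I, §2]. Let $r$ be the rank of the Gauss map of $S$. By this fact and generic smoothness, there is a smooth dense Zariski open set $S^\circ\subset S\setminus X$ such that:

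- $f$ is smooth on $J^\circ=f^{-1}(S^\circ)$;
- the differential of the Gauss map has constant rank $r$ on $S^\circ$;
- the Gauss fibre in $S^\circ$ through any point $u$ is $\Pi_u\cap S^\circ$, for a linear space $\Pi_u=\mathbb P(F_u)\subset S$.

For $u\in S^\circ$ the fibre $\Sigma_u$ is smooth and projective of pure dimension $\delta$. It may be disconnected.

Let $U_u\subset V$ be the affine tangent space to $S$ at $u$. The spaces $F_u\subset U_u$ form algebraic vector bundles on $S^\circ$. We denote their pullbacks to $J^\circ$ by $F\subset U$, and put
$$G=U/F .$$
The bundle $G$ has rank $r$ and is trivial on each $\Sigma_u$.

The next lemma extends Terracini's lemma across $E$.

**Lemma 2.**

(a) *On $J^\circ$ we have $T_1,T_2\subset U$, and the image of the sheaf map $T_2\to U/T_1$ is $(U/T_1)(-E)$.*

(b) *Let $j\in E\cap J^\circ$ lie over the tangent direction $v$ at $x\in X$. There is a holomorphic arc through $j$, contained in a fibre of $f$ and transverse to $E$, whose image under $p_1$ has velocity $v$ at $x$.*

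*Proof.* (a) Off $E$, the map $f$ is the projectivization of the addition map $(x_1,x_2)\mapsto x_1+x_2$ on affine cones. It is a submersion, so $U=T_1+T_2$ there.

By continuity $T_1,T_2\subset U$ on all of $J^\circ$. Since $T_1=T_2$ along $E$, the map $T_2\to U/T_1$ factors through $(U/T_1)(-E)$. We must show that it is onto this sheaf at points of $E$.

At such a point, $U$ is spanned by the partial derivatives of (1). Modulo $T_1$ and at $t=0$, the derivatives in $\alpha,\beta,v_i$ vanish. Those in $a_i$ and $t$ are $\beta\,\partial_i\partial_vg$ and $\frac\beta2\partial_v^2g$. So $U/T_1$ is spanned by the vectors $\partial_i\partial_vg(a)$.

The section $\partial_ig(a+tv)$ of $T_2$ is congruent modulo $T_1$ to
$$t\cdot\frac{\partial_ig(a+tv)-\partial_ig(a)}{t}.$$
The second factor is a section of $U$ whose value at $t=0$ is $\partial_i\partial_vg(a)$. This proves surjectivity.

(b) At $t=0$, consider the tangent vector
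$$(\dot\alpha,\dot\beta,\dot a,\dot v,\dot t)=(0,-\alpha,v,0,-2).$$
Its image under $d\Phi$ is
$$-\alpha\,\partial_vg+(\alpha\,\partial_vg+\beta\,\partial_v^2g)-\beta\,\partial_v^2g=0 .$$
Since $f$ is smooth at $j$, this vector is tangent to an arc in the fibre. That arc has $\dot t\ne0$ and $\dot a=v$. ∎

## 3. An exact sequence

**Proposition 3.** *The rank $r$ is even, say $r=2m$, and $m\le n-\delta$. The maps $T_i\to G$ have constant rank $m$ on $J^\circ$. Their images $W_1$ and $W_2=\iota^*W_1$ fit into an exact sequence of algebraic vector bundles*
$$0\to W_1\to G\to W_2(E)\to0 .\tag{2}$$

*Proof.* **Step 1: off $E$, the images are complementary.** Take a point of $J^\circ\setminus E$, represented by vectors $u=x_1+x_2$.

Let $\lambda\in V^*$ vanish on $U_u$. The restriction of $\lambda$ to the cone over $S$ has a critical point at $u$. Let $B_\lambda$ be its Hessian, a symmetric bilinear form on $U_u$. These forms are the components of the second fundamental form, that is, of the differential of the Gauss map. Hence
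$$F_u=\bigcap_\lambda\ker B_\lambda .$$

The pullback of $\lambda$ by the addition map is $\lambda(x_1)+\lambda(x_2)$, whose Hessian has no mixed terms. Therefore
$$B_\lambda(T_1,T_2)=0\quad\text{for all }\lambda .\tag{3}$$

Suppose $\xi_1+\xi_2\in F_u$ with $\xi_i\in T_i$. By (3),
$$B_\lambda(\xi_1,T_2)=0,\qquad B_\lambda(\xi_1,T_1)=B_\lambda(\xi_1+\xi_2,T_1)=0 .$$
Since $U_u=T_1+T_2$, we get $\xi_1\in F_u$, and then $\xi_2\in F_u$. So $G$ is the direct sum of the images of $T_1$ and $T_2$ at every point of $J^\circ\setminus E$.

The two ranks are lower semicontinuous and have constant sum. They are thus constant on the connected set $J^\circ\setminus E$. The involution $\iota$ exchanges them, so both equal $m=r/2$. In particular,
$$\dim(T_1\cap F)=n+1-m\quad\text{on }J^\circ\setminus E.\tag{4}$$

Note also that the tangent space to $S$ is $T_1+T_2$ at every point of $S^\circ$ on the line $x_1x_2$. So this line lies in $\Pi_u$.

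**Step 2: a dimension bound.** Fix $u\in S^\circ$. Put $\Pi=\Pi_u$ and $Y=f^{-1}(\Pi\cap S^\circ)$. Then $Y$ is smooth, and $Y\setminus E$ is dense in $Y$ by Lemma 2(b). Let $\Gamma$ be the closure of $p_1(Y)$.

By Step 1, $p_1$ maps $Y\setminus E$ into $X\cap\Pi$. Its differential therefore takes values in $TX\cap T\Pi$, which has dimension $n-m$ by (4). Hence
$$\Gamma\subset X\cap\Pi,\qquad\dim\Gamma\le n-m .\tag{5}$$
By Lemma 1, $p_1$ is finite on $\Sigma_u\subset Y$. So $\delta\le\dim\Gamma\le n-m$.

**Step 3: the rank does not drop on $E$.** Let $j\in E\cap\Sigma_u$ and $x=p_1(j)$. Let $\Lambda$ be the intersection of $\Pi$ with the embedded tangent space to $X$ at $x$. It is a linear space containing $x$ and $u$, so $\Lambda\cap S^\circ$ is dense in $\Lambda$.

Take any $u'\in\Lambda\cap S^\circ$. The tangent line $xu'$, with the marked point $u'$, defines a point of $E\cap Y$. Lemma 2(b) gives an arc in $\Sigma_{u'}\subset Y$ through this point. Its image under $p_1$ is an arc in $\Gamma$ through $x$, with nonzero velocity pointing towards $u'$.

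Thus the embedded tangent cone of $\Gamma$ at $x$ contains $\Lambda\cap S^\circ$, and hence contains $\Lambda$. By (5), $\dim\Lambda\le n-m$.

The rank of $T_1\to G$ at $j$ is $n-\dim\Lambda$, so it is at least $m$. By semicontinuity it equals $m$. Therefore $W_1$ and $W_2=\iota^*W_1$ are subbundles of $G$ of rank $m$ on all of $J^\circ$.

**Step 4: the sequence.** By Lemma 2(a), the sheaf map $W_2\to G/W_1$ has image $(G/W_1)(-E)$. A surjection between vector bundles of the same rank is an isomorphism. So $G/W_1\cong W_2(E)$. ∎

**Lemma 4.** *If $S\ne\mathbb P^N$, then $m\ge\delta$.*

*Proof.* Since $X$ is nondegenerate, $S$ is not linear, so $r>0$. Fix $u\in S^\circ$ and choose $\lambda$ with $B_\lambda\ne0$. Regard $B_\lambda$ as a form on $G_u$.

At a point $j\in\Sigma_u\setminus E$, the space $G_u$ is the orthogonal direct sum of $W_1(j)$ and $W_2(j)$. Replacing $j$ by $\iota j$ if necessary, choose $\xi\in W_1(j)$ with $B_\lambda(\xi,\xi)\ne0$. Put
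$$D=\{j'\in\Sigma_u:\ \xi\in W_1(j')\}.$$
This is the nonempty zero locus of a section of the rank $m$ bundle $G/W_1$. So $\dim D\ge\delta-m$.

By continuity, (3) holds on all of $\Sigma_u$. Along $E$ we have $W_1=W_2$, so $W_1$ is isotropic there. Hence the projective set $D$ misses the ample divisor $E\cap\Sigma_u$, and is finite. This gives $\delta\le m$. ∎

## 4. Integrality, and proofs of Theorems A and B

We use the homotopy form of the Barth–Larsen theorem ([Lar]; see also [Laz, §3.2]):

> If $X\subset\mathbb P^q$ is a smooth variety of dimension $n$, then $\pi_i(\mathbb P^q,X)=0$ for $i\le 2n-q+1$.

For rational cohomology classes, write $\equiv$ for equality in all degrees $\le2k$. Let $H=c_1(\mathcal O_X(1))$, and let $H_1,H_2$ be its pullbacks to $X\times X$.

**Lemma 5.** *In degrees $\le 2k$, the ring $H^*(X,\mathbb Q)$ is spanned by the powers of $H$. For every class $\theta$ in the topological K-theory of $X\times X$, there is a polynomial $P$ with integer coefficients such that*
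$$\operatorname{ch}\theta\equiv P(e^{H_1},e^{H_2}).$$

*Proof.* Projection from a linear space disjoint from $S$ embeds $X$ in $\mathbb P^s$. Since $2n-s+1=\delta$, the pair $(\mathbb P^s,X)$ is $\delta$-connected. So $H^i(\mathbb P^s)\to H^i(X)$ is an isomorphism for $i\le\delta-1$. As $2k\le\delta-1$, the first claim follows.

By the same connectivity, the inclusion of a linear $\mathbb P^k$ in $\mathbb P^s$ is homotopic to a continuous map $\varphi:\mathbb P^k\to X$. Then $\varphi^*\mathcal O_X(1)\cong\mathcal O(1)$ topologically, and $\varphi^*$ is an isomorphism on cohomology in degrees $\le2k$. By the Künneth formula, so is $(\varphi\times\varphi)^*$.

The ring $K(\mathbb P^k\times\mathbb P^k)$ is generated by $\mathcal O(1,0)$ and $\mathcal O(0,1)$. Write $(\varphi\times\varphi)^*\theta$ as an integer polynomial $P$ in these two bundles. Then $(\varphi\times\varphi)^*$ kills $\operatorname{ch}\theta-P(e^{H_1},e^{H_2})$, so this class vanishes in degrees $\le2k$. ∎

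Fix $u\in S^\circ$. Put $\Sigma=\Sigma_u$ and $h=c_1(\mathcal O(E)|_\Sigma)$.

**Lemma 6.** *For every algebraic vector bundle $W$ on $J^\circ$, there are integers $a_0,\dots,a_k$ with*
$$\operatorname{ch}(W|_\Sigma)\equiv\sum_{i=0}^k a_i\,(e^h-1)^i .$$

*Proof.* On a smooth quasi-projective variety, the Grothendieck groups of vector bundles and of coherent sheaves agree; denote both by $K_0$. Coherent sheaves extend from open subsets. So $[W]$ is the restriction of a class in $K_0(J)$.

We claim that the ring $K_0(J)$ is generated by $M^{\pm1}$, $\mathcal O(\pm E)$ and the pullbacks of classes on $X\times X$. By the projective bundle formula, it suffices to treat $K_0(Z)$. There is an exact sequence
$$K_0(E)\to K_0(Z)\to K_0(Z\setminus E)\to0,$$
and $K_0(X\times X)$ surjects onto the last group. Since $E=\mathbb P(T_X)$, the group $K_0(E)$ is spanned by the classes $(p_1^*A)(iE)|_E$, with $A\in K_0(X)$ and $i\in\mathbb Z$. The image of such a class in $K_0(Z)$ is
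$$(p_1^*A)(iE)\cdot\bigl(1-\mathcal O(-E)\bigr).$$
This proves the claim.

On $\Sigma$, the bundle $M$ is trivial and $H_1=H_2=h$, by Lemma 1. Lemma 5 now shows that $\operatorname{ch}(W|_\Sigma)$ agrees in degrees $\le 2k$ with an element of $\mathbb Z[e^h,e^{-h}]$. Finally, $e^{-h}=\sum_{i\ge0}(-1)^i(e^h-1)^i$ and $(e^h-1)^{k+1}\equiv0$. ∎

**Proof of Theorem A.** Proposition 3 and Lemma 4 give $r=2m$ and $\delta\le m\le n-\delta$.

Put $w=e^h-1$. By Lemma 6,
$$\operatorname{ch}(W_1|_\Sigma)\equiv\sum_{i=0}^k a_iw^i,\qquad a_i\in\mathbb Z .$$
The involution $\iota$ preserves $\Sigma$ and $h$, and $W_2=\iota^*W_1$. So the same formula holds for $W_2$. Since $G$ is trivial on $\Sigma$, sequence (2) gives
$$2m\equiv(2+w)\sum_{i=0}^ka_iw^i .$$

The class $h$ is ample and $\dim\Sigma=\delta\ge k$. Hence $1,w,\dots,w^k$ are linearly independent modulo classes of degree greater than $2k$. Comparing coefficients gives $a_0=m$ and $a_{i-1}=-2a_i$ for $1\le i\le k$. Therefore
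$$m=(-2)^ka_k .$$
Since $m>0$, we get $2^k\le m\le n-\delta$. The last inequality of the theorem follows from $\delta\le2k+2$. ∎

**Proof of Theorem B.** Suppose that $n\ge c+2\lceil\log_2c\rceil$ and that $X\subset\mathbb P^N$ is not linearly normal. Let $X'$ be the image of $X$ under the complete linear system $|\mathcal O_X(1)|$.

Then $X$ is an isomorphic projection of $X'$ from a nonempty centre, and this centre misses the secant variety $S'$ of $X'$. So $S'$ is not the whole ambient space, and $\dim S'\le N$. The secant defect of $X'$ thus satisfies $\delta'\ge n-c+1\ge1$. Theorem A gives
$$c\le2^{\lceil\log_2c\rceil}\le2^{\lfloor(\delta'-1)/2\rfloor}\le n-\delta'\le c-1,$$
a contradiction.

If $n\ge N/2+\log_2N$, then $c\le N/2$, and so $n-c\ge2\log_2N\ge2\lceil\log_2c\rceil$. ∎

## 5. Proof of Theorem C

A single fibre of $f$ gave a divisibility condition. When the fibres are quadrics, a one-parameter family of them gives an equation. A Chern character comparison in a similar spirit, on the conormal variety, appears in Fedorov's classification of smooth varieties with smooth dual [Fe].

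Let $X$ be an LQEL manifold, not a quadric, with $\delta\ge7$. Then $k\ge3$. Put $\mu=n-\delta$. We have $\mu\ge1$ and $s=n+\mu+1=2\mu+\delta+1$.

**The general fibre.** Take a general point $(x_1,x_2,u)\in J$. Let $Q\subset X$ be the $\delta$-dimensional quadric through $x_1$ and $x_2$. Its span $\mathbb P^{\delta+1}$ contains $u$, and $u\notin Q$.

The lines through $u$ in this span cut $Q$ in subschemes of length two. This defines a map $Q\to\Sigma_u$, which is a closed embedding because $p_1$ is a left inverse. As $\Sigma_u$ is smooth of dimension $\delta$, the image is a connected component.

Every component of a general fibre of $f$ contains a general point of $J$, and so has this form. On such a component, $\iota$ is the covering involution of the projection $Q\to\mathbb P^\delta$ from $u$.

**A family of quadrics.** Let $\Lambda\subset\mathbb P^N$ be a general linear space of codimension $s-1$. It misses $X$, because $s-1>n$. By Bertini's theorems, $\mathcal Q=f^{-1}(\Lambda)$ is smooth and irreducible of dimension $\delta+1$, and is transverse to $E$. Its normal bundle in $J$ is $M^{\oplus(s-1)}$.

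Let $\pi:\mathcal Q\to C$ be the map with connected fibres in the Stein factorization of $f|_{\mathcal Q}$. Then $C$ is a smooth projective curve, and $M|_{\mathcal Q}$ is the pullback of an ample bundle $M_C$ on $C$.

Sending a point to its line defines a map over $C$,
$$\rho:\mathcal Q\to\mathbb P\bigl((V\otimes\mathcal O_C)/M_C^{-1}\bigr).$$
By Lemma 1, $\rho^*\mathcal O(1)\cong L_1$ is ample on the fibres of $\pi$, so $\rho$ is finite.

The image of $\rho$ is irreducible, and its general fibre over $C$ is a linear $\mathbb P^\delta$. As $C$ is a smooth curve, the image is $\mathbb P(\mathcal F)$ for a subbundle $\mathcal F$ of rank $\delta+1$. Thus $\rho:\mathcal Q\to\mathbb P(\mathcal F)$ is a double cover of smooth varieties. Its covering involution is $\iota$, so its ramification divisor is $E\cap\mathcal Q$. We obtain an exact sequence
$$0\to T_{\mathcal Q}\to\rho^*T_{\mathbb P(\mathcal F)}\to\mathcal O_{E\cap\mathcal Q}(2E)\to0 .\tag{6}$$

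**Two computations of $\operatorname{ch}T_J$.** In $H^*(\mathcal Q,\mathbb Q)$ put
$$z=c_1(\mathcal O(E)),\qquad\eta=c_1(M),\qquad y=e^z .$$
Then $\eta^2=0$, $\eta z^\delta\ne0$, and $c_1(L_1)=c_1(L_2)=z+\eta$. Every class pulled back from $H^2(C,\mathbb Q)$ is a multiple of $\eta$. Write $\pi^*c_1(T_C)=\kappa\eta$.

The Euler sequence gives
$$\operatorname{ch}\rho^*T_{\mathbb P(\mathcal F)}=(\delta+1)y+\eta(by+\kappa)$$
for some $b\in\mathbb Q$. The last sheaf in (6) has Chern character $y^2-y$. Adding the normal bundle of $\mathcal Q$, we find
$$\operatorname{ch}T_J|_{\mathcal Q}=(\delta+2)y-y^2+s-1+\eta\,(by+\kappa+s-1).\tag{7}$$

For the second computation, the blow-up $Z\to X\times X$ gives an exact sequence
$$0\to T_Z\to p_1^*T_X\oplus p_2^*T_X\to (p_1^*T_X|_E)/\mathcal O_E(E)\to0 .$$
By Lemma 5, $\operatorname{ch}T_X\equiv\tau(H)$ for a polynomial $\tau$ with rational coefficients. On $\mathcal Q$, the last term therefore contributes $(1-y^{-1})(\tau(z+\eta)-y)$ in degrees $\le 2k$. Using $T_{J/Z}\cong\mathcal O(-E)$, we get
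$$\operatorname{ch}T_J|_{\mathcal Q}\equiv(1+y^{-1})\,\tau(z+\eta)+y-1+y^{-1}.\tag{8}$$

**Comparison.** For $1\le i\le\delta$, the classes $z^i$ and $\eta z^{i-1}$ are linearly independent. To see this, multiply a relation first by $\eta z^{\delta-i}$ and then by $z^{\delta+1-i}$.

So we may compare (7) and (8) as formal series in $z$ and $\eta$, with $\eta^2=0$, up to total degree $k$. Since $\tau(z+\eta)=\tau(z)+\eta\tau'(z)$, we obtain
$$(1+y^{-1})\,\tau(z)=(\delta+1)y-y^2-y^{-1}+s \pmod{z^{k+1}},\tag{9}$$
$$(1+y^{-1})\,\tau'(z)=by+\kappa+s-1\pmod{z^{k}}.\tag{10}$$

Solving (9), with $s=2\mu+\delta+1$, gives
$$\tau(z)=-y^2+(\delta+2)y+2\mu-1-\frac{2\mu}{y+1}\pmod{z^{k+1}} .$$
Differentiate, using $d/dz=y\,d/dy$, and substitute in (10):
$$-2y^2+\delta y+\delta+2+\frac{2\mu}{y+1}=by+\kappa+s-1\pmod{z^k}.\tag{11}$$

Put $w=y-1$, so that (11) holds modulo $w^k$. The right side is linear in $w$. The left side is
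$$(2\delta+\mu)+\Bigl(\delta-4-\frac\mu2\Bigr)w+\Bigl(\frac\mu4-2\Bigr)w^2-\frac\mu8\,w^3+\cdots .$$
Since $k\ge3$, the coefficient of $w^2$ vanishes, so $\mu=8$. If $\delta\ge9$, then $k\ge4$, and the coefficient of $w^3$ must vanish too. This is impossible. Hence $(n,\delta)$ is $(15,7)$ or $(16,8)$.

The first two coefficients now give $b=\delta-8$ and $\kappa=0$. We record the consequence:
$$\text{if }\delta\ge7,\text{ then }C\text{ has genus one.}\tag{12}$$
This agrees with the complexified Cayley plane, where $S$ is a cubic hypersurface and $C$ is a plane section of it.

**The case $\delta=8$.** We use three published results.

1. By [R, Theorem 2.3], an LQEL manifold with $\delta\ge3$ is Fano, with Picard group generated by $\mathcal O_X(1)$. Its variety of lines through a general point is an LQEL manifold in $\mathbb P^{n-1}$, of dimension $(n+\delta)/2-2$ and defect $\delta-2$. Here that dimension is $10$ and that defect is $6$.
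2. By [R, Corollary 3.1], an LQEL manifold of dimension $10$ and defect $6$ is the spinor variety in $\mathbb P^{15}$. This is also the variety of lines through a point of $E_6/P_1$.
3. By Mok [M], a Fano manifold of Picard number one is isomorphic to a given irreducible compact Hermitian symmetric space if their varieties of minimal rational tangents at general points are projectively equivalent.

Thus $X\cong E_6/P_1$, embedded by a subsystem of the ample generator of its Picard group. This proves Theorem C. ∎

## 6. Two consequences

**Corollary 7.** *Let $X$ be smooth and nondegenerate, with $S\ne\mathbb P^N$. Then $\delta\le8$ if the Gauss map of $S$ has its maximal possible rank $2(n-\delta)$. Also, $\delta\le 8$ whenever $n\le25$.*

*Proof.* We may assume $\delta\ge1$. Suppose $m=n-\delta$, and take a general point $(x_1,x_2,u)\in J$. Then $\dim\Pi_u=s-2m=\delta+1$. So $p_1(\Sigma_u)$ is a hypersurface in $\Pi_u$ containing $x_1$ and $x_2$.

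Since $S\neq\mathbb P^N$, we have $c\ge2$. By the trisecant lemma, the line $x_1x_2$ meets $X$ in exactly two reduced points. So this hypersurface is a quadric, $X$ is an LQEL manifold, and Theorem C applies.

If $\delta\ge9$, it follows that $m\le n-\delta-1$. Theorem A gives $m\ge16$, so $n\ge26$. ∎

**Corollary 8.** *Let $X$ be smooth and nondegenerate, of codimension $c\ge2$. Suppose $X$ is cut out scheme-theoretically by quadrics whose Koszul syzygies are generated by linear syzygies; property $N_2$ suffices. Then $n\le c+6$, and equality forces $X=E_6/P_1\subset\mathbb P^{26}$.*

*Proof.* Suppose $n\ge c+6$, so that $\delta\ge n-c+1\ge7$. Under the stated hypothesis, the entry locus $p_1(\Sigma_u)$ of a general point $u\in S$ is a single $\delta$-dimensional quadric ([V]; see [R, Proposition 1.4]). So $X$ is an LQEL manifold, and by the description in Section 5 the general fibre of $f$ is connected.

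If $S=\mathbb P^N$, then $C$ is the line $\Lambda$, contrary to (12). Hence $S\ne\mathbb P^N$ and $\delta\ge n-c+2\ge8$. Theorem C now gives $\delta=8$, $n=16$, $c=10$ and $X=E_6/P_1$. ∎

## References

- [AB] M. Atiyah, J. Berndt, *Projective planes, Severi varieties and spheres*, Surveys in Differential Geometry VIII (2003), 1–27.
- [Fe] T. Fedorov, *On dual varieties of smooth projective varieties*, arXiv:2611.34498.
- [FR] T. Fujita, J. Roberts, *Varieties with small secant varieties: the extremal case*, Amer. J. Math. 103 (1981), 953–976.
- [Fu] B. Fu, *Inductive characterizations of hyperquadrics*, Math. Ann. 340 (2008), 185–194.
- [H] R. Hartshorne, *Varieties of small codimension in projective space*, Bull. Amer. Math. Soc. 80 (1974), 1017–1032.
- [IR1] P. Ionescu, F. Russo, *Varieties with quadratic entry locus, II*, Compositio Math. 144 (2008), 949–962.
- [IR2] P. Ionescu, F. Russo, *On dual defective manifolds*, arXiv:1209.2049.
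- [La] J. M. Landsberg, *On degenerate secant and tangential varieties and local differential geometry*, Duke Math. J. 85 (1996), 605–634. Numbering as in arXiv:alg-geom/9412012.
- [Lar] M. E. Larsen, *On the topology of complex projective manifolds*, Invent. Math. 19 (1973), 251–260.
- [Laz] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.
- [LV] R. Lazarsfeld, A. Van de Ven, *Topics in the Geometry of Projective Space: Recent Work of F. L. Zak*, DMV Seminar 4, Birkhäuser, 1984.
- [M] N. Mok, *Recognizing certain rational homogeneous manifolds of Picard number 1 from their varieties of minimal rational tangents*, AMS/IP Stud. Adv. Math. 42 (2008), 41–61.
- [N] O. Nash, *K-theory, LQEL manifolds and Severi varieties*, Geom. Topol. 18 (2014), 1245–1260.
- [R] F. Russo, *Varieties with quadratic entry locus, I*, Math. Ann. 344 (2009), 597–617. Numbering as in arXiv:math/0701889.
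- [T] H. Tango, *Remark on varieties with small secant varieties*, Bull. Kyoto Univ. Ed. Ser. B 60 (1982), 1–10.
- [V] P. Vermeire, *Some results on secant varieties leading to a geometric flip construction*, Compositio Math. 125 (2001), 263–282.
- [Z] F. L. Zak, *Tangents and Secants of Algebraic Varieties*, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.
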